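\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\title{\bf Optimal Gaussian Coupling of the Half-Space Empirical Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
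We determine the optimal rate of strong approximation for the empirical process indexed by half-spaces, that is, for all one-dimensional projections of a sample at once. For every distribution on $\R^d$, $d\ge2$, the process can be coupled with its Gaussian limit so that the expected uniform error is $O(n^{-1/(2d)})$. A matching lower bound holds whenever the distribution has a density bounded above and below on some cube. The upper bound removes both the logarithmic factor and the density conditions from the bounds of Massart and Rio. It holds more generally for every class of Vapnik--Chervonenkis dimension $d\ge 2$ on any probability space, where it is again optimal, and it extends to the multiplier bootstrap. The coupling is built from infinitesimal optimal transport plans between Gaussian laws, for a quadratic cost that adapts to the error accumulated so far.
\end{abstract}

\section{Introduction}
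\label{sec:introduction}

We construct a Gaussian coupling of the \textit{half-space} empirical process whose error has the smallest possible order. The construction works for every distribution. It uses no geometry beyond a bound on covering numbers, and so it also gives the optimal worst-case rate for Vapnik--Chervonenkis (VC) classes of each dimension $d\ge2$.

On the real line, \citet{kmt} coupled the empirical process with a Brownian bridge with uniform error of order $n^{-1/2}\log n$, which is optimal. In $\R^d$, the affine invariant analogue of this process records the empirical distribution function of every projection $\theta^\top X$. It underlies multivariate confidence sets \citep{beran}, half-space depth, and sliced Wasserstein distances \citep{rabin}. \citet{beck} showed that the univariate rate does not survive in higher dimension: for the class of Euclidean balls, no coupling has error of smaller order than $n^{-1/(2d)}$. For VC classes of sets with regular boundaries, half-spaces included, \citet{massart} obtained the upper bound $n^{-1/(2d)}(\log n)^{3/2}$, and \citet{rio} improved it to $n^{-1/(2d)}(\log n)^{1/2}$. See \citet{koltchinskii} and \citet{cattaneo} for extensions. The bounds of Massart and Rio rest on dyadic partitions and require a regular density. Without such conditions the known rates are much slower. For example, \citet{berthet} give $n^{-1/(10d+2)}$ up to logarithms. As far as we know, the exact order has been open even for half-planes under the uniform distribution on a square, and the optimal exponent has been open for general VC classes.

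We show that the answer to both questions is $n^{-1/(2d)}$, with no logarithm. The same order appears in geometric discrepancy, where \citet{matousek95} removed the logarithm from the upper bound for half-spaces by partial coloring. There one needs a single good configuration. Here every configuration must be matched to a Gaussian path, in such a way that both marginal laws are exact.

Our starting point is the martingale coupling of \citet{emz}, which matches Gaussian increments with nearby covariances. If the rule for matching is fixed in advance, a union bound over the class costs a factor $\sqrt{\log n}$. We instead confine the error with a convex barrier, as in algorithmic discrepancy theory \citep{lovett,blv}, and at each instant use the optimal transport plan for the Hessian of the barrier. This raises a difficulty, since the cost now depends on the random covariance that is being transported. The main step of the proof is a transport bound that holds simultaneously for all costs the barrier can produce. We obtain it by chaining over ridge projection matrices, with nets supplied by spectral sparsification \citep{bss,cnw}.

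Section~\ref{sec:background} collects definitions and three published results that we use. Section~\ref{sec:main} states the general theorem and describes the coupling. Section~\ref{sec:halfspaces} gives the matching bounds for half-spaces, and Section~\ref{sec:bootstrap} treats the multiplier bootstrap. All proofs are in Appendix~\ref{sec:proofs}.

We write $|\cdot|$ for the Euclidean norm of a vector or the size of a set. For matrices, $\|\cdot\|$ and $\|\cdot\|_F$ are the operator and Frobenius norms, $\Id$ is the identity, and $\preceq$ is the positive semidefinite order. The law of $U$ is $\LL(U)$, and $Pf=\int f\,dP$. The letters $C$ and $c$ denote positive constants whose values may change between lines.

\section{Background on Couplings and Wasserstein Distance}
\label{sec:background}

Let $X_1,X_2,\ldots$ be i.i.d.\ with law $P$, and let $P_n$ be the empirical measure of the first $n$ observations. The empirical process indexed by a class $\FF$ is
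\[
\G_n(f)=\sqrt n\,(P_nf-Pf),\qquad f\in\FF .
\]
A $P$-Brownian bridge $\G$ is a centered Gaussian process with covariance $P(fg)-Pf\,Pg$. We put $\|z\|_\FF=\sup_{f\in\FF}|z(f)|$.

A seminorm $\|\cdot\|_*$ on a finite-dimensional space defines a Wasserstein pseudodistance
\[
\WW_*(U,U')=\inf\E\|U-U'\|_*,
\]
where the infimum is over all couplings of the two laws. We use it with $\|\cdot\|_\FF$ for finite $\FF$, and with $\|z\|_V=\max_{v\in V}|\langle v,z\rangle|$ for finite $V\subset\R^m$. It satisfies the triangle inequality, and it does not increase when the same independent vector is added to both arguments. Moreover, if $T$ is a function of a random element $Y$ and $U'$ is independent of $Y$, then
\begin{equation}
\label{eq:conditional}
\WW_*(T+U,\,T+U')\le \E\,\WW_*\big(\LL(U\mid Y),\,U'\big).
\end{equation}
These facts follow from Kantorovich duality.

We use three further results.

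\smallskip\noindent\textbf{Packing} (\citealp{haussler}; in this form, \citealp[Lemma~5.14]{matousek99}). Suppose that a class of sets cuts out at most $C_1k^d$ subsets from any $k\ge 1$ points. On a ground set of $N$ points, any subfamily whose pairwise symmetric differences exceed $\delta N$, with $0<\delta\le1$, has at most $C_2\delta^{-d}$ members. Here $C_2$ depends only on $C_1$ and $d$.

\smallskip\noindent\textbf{Sparsification} (\citealp{cnw}, extending \citealp{bss}). Let $(z_a)$ be finitely many vectors with $\|\sum_a z_az_a^\top\|\le1$ and $\sum_a|z_a|^2\le k$, where $k\ge1$. For $0<\eps<1$ there are numbers $t_a\ge0$, at most $Ck\eps^{-2}$ of them nonzero, such that $\|\sum_a(t_a-1)z_az_a^\top\|\le\eps$. The constant $C$ is absolute.

\smallskip\noindent\textbf{Concentration} \citep{talagrand}. Let $s$ have independent coordinates in $[-b,b]$. A convex $L$-Lipschitz function of $s$ is sub-Gaussian about its mean with parameter $CbL$. Consequently, if $\varphi_1,\ldots,\varphi_N$ are $L$-Lipschitz seminorms, then
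\begin{equation}
\label{eq:maximal}
\E\max_{k\le N}\varphi_k(s)^2\le C\Big(\max_{k\le N}\E\varphi_k(s)^2+b^2L^2\log(2N)\Big).
\end{equation}

\section{Gaussian Coupling of Empirical Processes}
\label{sec:main}

\subsection{Rate of Approximation}

We impose two conditions on the class and none on the distribution.

\begin{assumption}[Boundedness]\label{as:bounded}
$\FF$ is a countable class of measurable functions with values in $[-1,1]$.
\end{assumption}

\begin{assumption}[Uniform entropy]\label{as:entropy}
There are real numbers $A\ge1$ and $d\ge2$ with the following property. For all points $x_1,\ldots,x_k$, not necessarily distinct, and every real $r\ge1$, there is $\FF'\subset\FF$ with $|\FF'|\le r$ and
\[
\sup_{f\in\FF}\min_{f'\in\FF'}\frac1k\sum_{i=1}^k\big(f(x_i)-f'(x_i)\big)^2\le Ar^{-1/d}.
\]
\end{assumption}

Assumption~\ref{as:entropy} says that the empirical $L^2$ covering numbers are $O(\eps^{-2d})$. By the packing theorem and Sauer's lemma, it holds for the indicators of any class of VC dimension at most $d$, with $A$ depending only on $d$.

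\begin{theorem}\label{thm:main}
Suppose that Assumptions~\ref{as:bounded} and~\ref{as:entropy} hold. For every $P$ and every $n\ge1$ there is a $P$-Brownian bridge $\G$, defined on an extension of the probability space of the sample, such that
\[
\E\|\G_n-\G\|_\FF\le C\,n^{-1/(2d)} .
\]
The constant $C$ depends only on $A$ and $d$.
\end{theorem}

Theorem~\ref{thm:main} is proved in Appendix~\ref{sec:proofmain}, by repeated halving of the sample and the two finite-dimensional couplings below.

\subsection{Construction of the Coupling}

Call a finite nonempty set $V\subset[-2,2]^m$ \textit{admissible} if, for every $I\subset\{1,\ldots,m\}$ and every real $r\ge1$, there is $V'\subset V$ with $|V'|\le r$ and
\begin{equation}
\label{eq:admissible}
\max_{v\in V}\min_{v'\in V'}\sum_{i\in I}(v_i-v_i')^2\le 2A\,|I|\,r^{-1/d}.
\end{equation}
Restricting an admissible set to some of its coordinates gives an admissible set. Call a random diagonal matrix $S$ a \textit{$b$-perturbation} if $\Id+S\succeq0$ and $S=S'+S''$, where each of $S'$ and $S''$ is diagonal with independent centered entries in $[-b,b]$. The two summands may depend on each other. Put
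\[
\alpha=\frac12-\frac1{2d}.
\]

\begin{proposition}[Martingale coupling]\label{prop:martingale}
Let $V\subset\R^m$ be admissible, and let $B$ be an $m$-dimensional Brownian motion for a filtration $(\mathcal G_t)$. Let $\rho:[0,1]\to[0,b]$ be deterministic and measurable. Let $(S_t)$ be progressively measurable, with each $S_t$ a $b$-perturbation, and set
\[
U=\int_0^1\sqrt{\rho(t)}\,(\Id+S_t)^{1/2}\,dB_t .
\]
There is a vector $U'\sim\NN\big(0,(\int_0^1\rho)\,\Id\big)$, independent of $\mathcal G_0$, such that $\E\|U-U'\|_V\le Cm^{\alpha}$. The constant depends only on $A$, $d$ and $b$.
\end{proposition}

We take $U'=\int_0^1\sqrt{\rho(t)}\,O_t\,dB_t$ with orthogonal matrices $O_t$. Every adapted choice of $O_t$ gives the required law. We use this freedom to minimize the It\^o drift of a barrier function $\Phi$ of the current error. The set where $\Phi$ is finite has radius $Cm^\alpha$ in the seminorm $\|\cdot\|_V$.

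Random signs cannot be written as such integrals, because the volatility in Proposition~\ref{prop:martingale} is bounded. The sum of a sign and an independent Gaussian variable can. A recursion in which half of the coordinates supply Gaussian noise for the other half then gives the next result.

\begin{proposition}[Signs and Gaussians]\label{prop:signs}
Let $V\subset\R^m$ be admissible, let $\xi$ be uniform on $\{-1,1\}^m$, and let $g\sim\NN(0,\Id)$. Then $\WW_V(\xi,g)\le Cm^\alpha$, where $C$ depends only on $A$ and $d$.
\end{proposition}

\section{Example: Half-Spaces}
\label{sec:halfspaces}

Let $\HH$ be the class of indicators of the half-spaces $H_{\theta,t}=\{x\in\R^d:\theta^\top x\le t\}$, with $|\theta|=1$ and $t\in\R$. We take the version of $\G$ whose paths are bounded and uniformly continuous in the $L^2(P)$ distance. It exists by Dudley's entropy theorem.

\begin{theorem}\label{thm:halfspaces}
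Let $d\ge2$ be an integer.
\begin{enumerate}
\item[(i)] For every distribution $P$ on $\R^d$ and every $n\ge1$, some coupling satisfies
\[
\E\|\G_n-\G\|_\HH\le C_d\,n^{-1/(2d)}.
\]
\item[(ii)] Suppose that on some cube $P$ has a density lying between two positive constants. Then there is $c_P>0$ such that, for every $n\ge1$, every coupling satisfies
\[
\E\|\G_n-\G\|_\HH\ge c_P\,n^{-1/(2d)}.
\]
\end{enumerate}
\end{theorem}

Part (ii) is the half-space counterpart of the lower bound of \citet{beck}. Its proof, in Appendix~\ref{sec:proofhalf}, uses only the half-spaces with $\theta_d>0$. These form a class of VC dimension $d$. Hence the rate in Theorem~\ref{thm:main} is the best possible for classes of each VC dimension $d\ge2$.

Part (i) also approximates sliced transport statistics. Let $P^\theta$ and $P_n^\theta$ be the images of $P$ and $P_n$ under $x\mapsto\theta^\top x$. On the line, the Wasserstein distance $W_1$ is the $L^1$ distance between distribution functions. So if $P$ is supported in the unit ball,
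\[
\E\sup_{|\theta|=1}\left|\sqrt n\,W_1(P_n^\theta,P^\theta)-\int_{-1}^1|\G(H_{\theta,t})|\,dt\right|\le 2C_d\,n^{-1/(2d)} .
\]
Averaging or maximizing over $\theta$ covers the sliced and max-sliced distances. We do not claim that the rate is optimal for these particular functionals.

\section{Application to the Multiplier Bootstrap}
\label{sec:bootstrap}

The law of $\G$ depends on $P$, and is commonly estimated by the conditional law of
\[
\G_n^*(f)=\frac1{\sqrt n}\sum_{i=1}^n\xi_i\big(f(X_i)-P_nf\big).
\]
Here the $\xi_i$ are i.i.d.\ random signs or i.i.d.\ standard normal variables, independent of the sample. The entire bootstrap process is accurate at the rate of Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:bootstrap}
Suppose that Assumptions~\ref{as:bounded} and~\ref{as:entropy} hold. On an extension of the probability space there is a $P$-Brownian bridge $\G$, independent of $X_1,\ldots,X_n$, such that $\E\|\G_n^*-\G\|_\FF\le Cn^{-1/(2d)}$. The constant depends only on $A$ and $d$.
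\end{corollary}

\section{Conclusion}
\label{sec:conclusion}

We have shown that $n^{-1/(2d)}$ is the exact order of Gaussian coupling for half-spaces in $\R^d$, and the exact worst-case order for classes of VC dimension $d\ge2$.

The results have limitations. They bound the expected error at a fixed sample size, and do not give an almost sure approximation of the whole sequence. We have not tracked how the constants depend on $d$. Covering numbers also do not determine the rate for every individual class. For Euclidean balls in $\R^d$, Assumption~\ref{as:entropy} holds with $d+1$ in place of $d$, so the bound of \citet{rio} remains better under his density conditions.

It would be useful to extend Theorem~\ref{thm:main} to non-integer entropy exponents $1<d<2$ and to unbounded classes. At $d=1$ a logarithm is necessary, by \citet{kmt}.

\newpage
\appendix
\begin{center}\Large Supplementary Materials for ``Optimal Gaussian Coupling of the Half-Space Empirical Process''\end{center}

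\section{Proofs}
\label{sec:proofs}

Unless stated otherwise, constants depend only on $A$, $d$ and $b$.

\subsection{Proof of Proposition~\ref{prop:martingale}}

For $M\succeq0$ and $x>0$, define the ridge projection
\[
R_x(M)=M(M+x\Id)^{-1}=\Id-x(M+x\Id)^{-1}.
\]
It satisfies $0\preceq R_x(M)\preceq\Id$. The first lemma is a Gaussian form of the comparison between $W_2$ and $\dot H^{-1}$ in \citet{peyre}, and follows the same interpolation.

\begin{lemma}[Gaussian transport]\label{lem:transport}
Let $M\succeq0$, and let $S$ be symmetric with $\Id+S\succeq0$. There is an orthogonal matrix $O$ such that
\[
\big\|M^{1/2}\big((\Id+S)^{1/2}-O\big)\big\|_F^2\le32\int_0^{\|M\|}\|R_x(M)\,S\,R_x(M)\|_F^2\,dx .
\]
\end{lemma}

\begin{proof}
By continuity and compactness of the orthogonal group, we may assume $M\succ0$. Work in an eigenbasis of $M$, with eigenvalues $\lambda_k$. Put
\[
D=M^{1/2}SM^{1/2},\qquad \Sigma_t=M+tD\succeq(1-t)M,\qquad Q=\sum_{k,l}\frac{D_{kl}^2}{\lambda_k+\lambda_l}.
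\]
For $0\le t<1$, let $H_t$ be the symmetric solution of $H_t\Sigma_t+\Sigma_tH_t=D$. Solve $\dot Z_t=H_tZ_t$ with $Z_0=M^{1/2}$. Then $Z_tZ_t^\top=\Sigma_t$, because both sides solve the same linear differential equation. By Cauchy--Schwarz,
\[
\|\dot Z_t\|_F^2=\tr(H_t\Sigma_tH_t)=\tfrac12\tr(H_tD)\le\tfrac12\sqrt{2Q\tr(H_tMH_t)}\le\sqrt{\frac{Q}{2(1-t)}}\;\|\dot Z_t\|_F .
\]
Thus $Z_1=\lim_{t\uparrow1}Z_t$ exists and $\|Z_1-Z_0\|_F^2\le2Q$. Polar decomposition gives $Z_1=M^{1/2}(\Id+S)^{1/2}O^\top$ with $O$ orthogonal. For this $O$, the left side in the lemma equals $\|Z_1-Z_0\|_F^2$. Finally,
\[
Q\le\sum_{k,l}\min(\lambda_k,\lambda_l)S_{kl}^2=\int_0^{\|M\|}\sum_{k,l:\ \lambda_k,\lambda_l>x}S_{kl}^2\,dx ,
\]
and $\lambda/(\lambda+x)\ge1/2$ whenever $\lambda>x$.
\end{proof}

Now fix an admissible $V\subset\R^m$, and set
\[
\Delta=m^\alpha,\qquad \beta=\frac d{d+1},\qquad\text{so that}\qquad 2\beta\ge\beta+\beta^2\ge\frac{10}9 .
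\]
By \eqref{eq:admissible}, for $j\ge0$ there is $V_j\subset V$ with $|V_j|\le m2^{jd}$ that approximates each point of $V$ within squared distance $2A\Delta^22^{-j}$. Since $V$ is finite, $V_J=V$ for some $J$. Let $\cA_0=V_0$. For $1\le j\le J$, let $\cA_j$ consist of the differences between each point of $V_j$ and a chosen nearest point of $V_{j-1}$. Write $\cA$ for the disjoint union of the $\cA_j$. Each $a\in\cA$ lies in $V\cup(V-V)\subset[-4,4]^m$, and
\begin{equation}
\label{eq:chain}
|\cA_j|\le m2^{jd},\qquad |a|^2\le C\Delta^22^{-j}\ \ (a\in\cA_j,\ j\ge1),\qquad \|z\|_V\le\sum_{j=0}^J\max_{a\in\cA_j}|\langle a,z\rangle| .
\end{equation}
For nonnegative weights $w=(w_a)_{a\in\cA}$, put
\[
M_w=\Delta^{-2}\sum_{a\in\cA}w_a\,aa^\top .
\]

\begin{lemma}[Diagonal of a ridge projection]\label{lem:leverage}
Let $\sum_aw_a\le2m$, $y\ge2$, and $R=R_y(M_w)$. Then
\[
\tr R\le Cmy^{-\beta},\qquad \sum_iR_{ii}^2\le Cmy^{-2\beta}.
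\]
Moreover, there is a set $I(R)$ of coordinates such that
\[
\sum_{i\in I(R)}R_{ii}\le Cmy^{-\beta-\beta^2},\qquad \max_{i\notin I(R)}R_{ii}\le Cy^{-\beta^2}.
\]
\end{lemma}

\begin{proof}
Fix a nonempty set $I$ of coordinates and a real $r>0$. There is a subspace of $\R^I$ of dimension at most $r$ that lies within squared distance $C|I|r^{-1/d}$ of the restriction of every $a\in\cA$. For $r\ge1$ take the span of the restricted net in \eqref{eq:admissible}, and for $r<1$ take $\{0\}$. Hence the eigenvalues $\mu_1\ge\mu_2\ge\cdots$ of the principal submatrix $(M_w)_{II}$ satisfy
\[
\sum_{k>r}\mu_k\le C\Delta^{-2}m\,|I|\,r^{-1/d}=C|I|(m/r)^{1/d}.
\]
Every positive definite $T$ satisfies $(T^{-1})_{II}\succeq(T_{II})^{-1}$. Taking $T=M_w+y\Id$ gives $R_{II}\preceq R_y((M_w)_{II})$, and therefore
\[
\sum_{i\in I}R_{ii}\le\sum_k\frac{\mu_k}{\mu_k+y}\le r+\frac{C|I|}y\Big(\frac mr\Big)^{1/d}.
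\]
The choice $r=m(|I|/(my))^\beta$ yields
\begin{equation}
\label{eq:hereditary}
\sum_{i\in I}R_{ii}\le Cm\Big(\frac{|I|}{my}\Big)^\beta .
\end{equation}
This includes the trace bound. It also shows that the $k$-th largest diagonal entry is at most $Cy^{-\beta}(m/k)^{1-\beta}$. Summing squares gives the second bound, because $2(1-\beta)\le2/3$. Let $I(R)$ index the $\lfloor my^{-\beta}\rfloor$ largest diagonal entries. The last two claims follow from \eqref{eq:hereditary} and from the bound on the next largest entry.
\end{proof}

In the next two lemmas, fix $\cB\subset\cA$ and $2\le y\le144\,m^{1+1/d}$. Put $p=4d+8$ and $r=my^{-\beta}$, so that $r\ge1/144$. Let $\cR(\cB,y)$ be the set of matrices $R_y(M_w)$ for which
\begin{equation}
\label{eq:weights}
w_a\ge y^{-p}\ \text{ on }\cB,\qquad w_a=0\ \text{ off }\cB,\qquad \sum_aw_a\le m .
\end{equation}
We may assume that this set is nonempty, which forces $|\cB|\le my^p$.

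\begin{lemma}[Nets of ridge projections]\label{lem:nets}
For each integer $\ell\ge1$ there is a set $\cR_\ell$ of matrices of the form $R_y(M_{w'})$, with $\sum_aw_a'\le2m$, such that $\log|\cR_\ell|\le Cr4^\ell\log y$ and every member of $\cR(\cB,y)$ is within operator norm $2^{-\ell}$ of a member of $\cR_\ell$.
\end{lemma}

\begin{proof}
Let $w$ satisfy \eqref{eq:weights}, and put $T=M_w+y\Id$ and $\eps=2^{-\ell-2}$. The vectors
\[
z_a=\sqrt{w_a}\,\big(\Delta^{-1}T^{-1/2}a,\ m^{-1/2}\big)\in\R^{m+1}
\]
satisfy $\|\sum_az_az_a^\top\|\le2$. By Lemma~\ref{lem:leverage}, $\sum_a|z_a|^2\le\tr R_y(M_w)+1\le Cr$. Sparsification gives $t_a\ge0$, at most $k=\lceil Cr4^\ell\rceil$ of them nonzero, with $\|\sum_a(t_a-1)z_az_a^\top\|\le\eps$. The two diagonal blocks of this matrix show that
\[
-\eps T\preceq M_{tw}-M_w\preceq\eps T,\qquad \sum_at_aw_a\le2m .
\]
Round each $t_aw_a$ down to an integer multiple $w_a'$ of $\eps y^{-p}$. By \eqref{eq:weights} this removes at most $\eps w_a$, so
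\[
(1-2\eps)T\preceq M_{w'}+y\Id\preceq(1+\eps)T .
\]
Inverting and using $yT^{-1}\preceq\Id$ gives $\|R_y(M_{w'})-R_y(M_w)\|\le4\eps=2^{-\ell}$.

It remains to count the possible $w'$. Each is specified by a subset of $\cB$ of size at most $k$ and by $k$ nonnegative integers with sum at most $N=\lceil2my^p/\eps\rceil$. Since $|\cB|\le N$, there are at most $\binom{N+k}{k}^2\le(e(N+k)/k)^{2k}$ choices. The claim follows from $N/k\le Cy^{p+1}$.
\end{proof}

The logarithm in Lemma~\ref{lem:nets} is $\log y$ and not $\log m$, which is why none appears in the final bound. We now chain in operator norm, a device also used for chaos processes by \citet{kmr}.

\begin{lemma}[Uniform compression]\label{lem:uniform}
If $S$ is a $b$-perturbation, then
\[
\E\sup_{R\in\cR(\cB,y)}\|RSR\|_F^2\le Cmy^{-11/10}.
\]
\end{lemma}

\begin{proof}
By the triangle inequality, it suffices to treat $S=\diag(s)$ with independent centered $s_i\in[-b,b]$. Let $L=\lceil\log_2y\rceil$, $\cR_0=\{0\}$, and $R^{(0)}=0$. Given $R$, choose $R^{(\ell)}\in\cR_\ell$ with $\|R-R^{(\ell)}\|\le2^{-\ell}$. Then
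\begin{equation}
\label{eq:end}
\|RSR-R^{(L)}SR^{(L)}\|_F\le C\sqrt m/y .
\end{equation}
For $1\le\ell\le L$, put $D=R^{(\ell)}-R^{(\ell-1)}$. We have $\|D\|\le3\cdot2^{-\ell}$ and
\[
R^{(\ell)}SR^{(\ell)}-R^{(\ell-1)}SR^{(\ell-1)}=R^{(\ell)}SD+DSR^{(\ell-1)} .
\]
So we must bound $\|TSD\|_F$ for $T\in\{R^{(\ell)},R^{(\ell-1)}\}$. The pair $(T,D)$ ranges over a deterministic set of size at most $\exp(Cr4^\ell\log y)$.

Split $S=S_I+S_{I^c}$ according to the set $I=I(T)$ of Lemma~\ref{lem:leverage}. Let $e_i$ be the coordinate vectors, and note that $|Te_i|^2\le T_{ii}$. The first part has the deterministic bound
\[
\|TS_ID\|_F^2\le b^2\|D\|^2\sum_{i\in I}T_{ii}\le Cmy^{-\beta-\beta^2}.
\]
The second part, $\varphi(s)=\|TS_{I^c}D\|_F$, is a seminorm in $s$. It satisfies
\[
\varphi(s)^2\le\|D\|^2\sum_{i\notin I}s_i^2T_{ii}\le C4^{-\ell}y^{-\beta^2}|s|^2 ,
\]
which bounds its Lipschitz constant. By independence and Lemma~\ref{lem:leverage},
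\[
\E\varphi(s)^2\le b^2\sum_i|Te_i|^2|De_i|^2\le2b^2\sum_iT_{ii}\big(R^{(\ell)}_{ii}+R^{(\ell-1)}_{ii}\big)\le Cmy^{-2\beta}.
\]
Applying \eqref{eq:maximal} and recalling that $r=my^{-\beta}$, we obtain
\[
\E\max_{(T,D)}\|TSD\|_F^2\le Cmy^{-\beta-\beta^2}+C4^{-\ell}y^{-\beta^2}\cdot r4^\ell\log y\le Cmy^{-10/9}\log y .
\]
Sum the $L$ links by Minkowski's inequality and add \eqref{eq:end}. The expectation in the lemma is at most $Cmy^{-10/9}\log^3y\le Cmy^{-11/10}$.
\end{proof}

We next define the barrier. Put $\gamma=1/25$, and let $F_j$ be the maximal solution of
\[
F_j''=2^jF_j+F_j^{1+\gamma},\qquad F_j(0)=2^{-j(d+1)},\qquad F_j'(0)=0 .
\]
It is even and convex, with minimum at $0$. Set $F_j=+\infty$ outside its interval of existence, and define
\[
\Phi(z)=\sum_{j=0}^J\sum_{a\in\cA_j}F_j\big(\langle a,z\rangle/\Delta\big),\qquad K=\{z\in\R^m:\Phi(z)\le4m\}.
\]

\begin{lemma}[Barrier]\label{lem:barrier}
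We have $\min\Phi=\Phi(0)\le2m$, and $\|z\|_V\le C\Delta$ for all $z\in K$.
\end{lemma}

\begin{proof}
The first claim follows from $|\cA_j|F_j(0)\le m2^{-j}$. Since $F_j(t)\ge F_j(0)\cosh(2^{j/2}t)$, the function $F_j$ reaches the value $2^{1+j/\gamma}$ by time $C(j+1)2^{-j/2}$. Multiplying the differential equation by $F_j'$ and integrating gives
\[
(F_j')^2\ge\frac2{2+\gamma}\big(F_j^{2+\gamma}-1\big)\ge\frac12F_j^{2+\gamma}\qquad\text{when }F_j\ge2 .
\]
So $F_j$ blows up within a further time $C(2^{j/\gamma})^{-\gamma/2}=C2^{-j/2}$. Thus $|\langle a,z\rangle|\le C\Delta(j+1)2^{-j/2}$ for $z\in K$ and $a\in\cA_j$. Now sum over $j$ in \eqref{eq:chain}.
\end{proof}

For $z\in K$ and orthogonal $O$, put
\[
q(z,S,O)=\tr\big(\Gamma^\top\,\nabla^2\Phi(z)\,\Gamma\big),\qquad\text{where }\Gamma=(\Id+S)^{1/2}-O .
\]

\begin{lemma}[Drift]\label{lem:drift}
If $S$ is a $b$-perturbation, then $\E\sup_{z\in K}\min_Oq(z,S,O)\le Cm$.
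\end{lemma}

\begin{proof}
Fix $z\in K$. For $a\in\cA_j$, put $\psi_a=F_j(\langle a,z\rangle/\Delta)$ and $w_a=\psi_a(1+\psi_a^\gamma)$. Then $\sum_a\psi_a\le4m$ and
\[
\nabla^2\Phi(z)\preceq M_w+\Delta^{-2}\sum_{j\ge1}\sum_{a\in\cA_j}2^j\psi_a\,aa^\top .
\]
By \eqref{eq:chain}, the second matrix has trace at most $Cm$. Since $\|\Gamma\|\le C$, it contributes at most $Cm$ to $q$ for any $O$. Also $\sum_aw_a\le9m^{1+\gamma}$ and $|a|^2\le16m$, so $\|M_w\|\le x_*:=144\,m^{1+1/d+\gamma}$. Apply Lemma~\ref{lem:transport}, and bound the integrand by $\|S\|_F^2\le Cm$ for $x\le200$. This gives
\begin{equation}
\label{eq:driftintegral}
\min_Oq(z,S,O)\le Cm+32\int_{200\le x\le x_*}\|R_x(M_w)\,S\,R_x(M_w)\|_F^2\,dx .
\end{equation}

Fix $x$ in this range, and let $\cB_x$ be the union of the $\cA_j$ with $2^j\le x^2$. We truncate the weights twice:
\[
w_a'=\psi_a\big(1+\min(\psi_a,x^2)^\gamma\big),\qquad w_a''=w_a'\,\mathbf 1\{a\in\cB_x\}.
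\]
Note that $\sum_aw_a'\le8mx^{2\gamma}$. For $M,M'\succeq0$, the matrix
\[
R_x(M)-R_x(M')=x(M'+x\Id)^{-1}(M-M')(M+x\Id)^{-1}
\]
has operator norm at most $1$. When $M\succeq M'$, its squared Frobenius norm is therefore at most $\operatorname{rank}(M-M')$, and also at most $\tr(M-M')/x$. The weights $w$ and $w'$ differ in at most $4m/x^2$ places. By \eqref{eq:chain}, $\tr(M_{w'}-M_{w''})\le Cmx^{2\gamma-2}$. Hence
\begin{equation}
\label{eq:truncation}
\|R_x(M_w)-R_x(M_{w''})\|_F^2\le Cm/x^2 .
\end{equation}

Put $\tilde w=w''/(8x^{2\gamma})$ and $y=x^{1-2\gamma}/8$, so that $R_x(M_{w''})=R_y(M_{\tilde w})$. The range of $x$ implies $\sqrt x\le y\le144\,m^{1+1/d}$. Moreover $\sum_a\tilde w_a\le m$, and on $\cB_x$ we have
\[
\tilde w_a\ge x^{-2(d+1)-2\gamma}/8\ge x^{-2d-4}\ge y^{-p}.
\]
Thus $R_x(M_{w''})$ belongs to $\cR(\cB_x,y)$, a set that does not depend on $z$. Lemma~\ref{lem:uniform} and \eqref{eq:truncation} give
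\[
\E\sup_{z\in K}\|R_x(M_w)\,S\,R_x(M_w)\|_F^2\le Cm\big(x^{-2}+x^{-11(1-2\gamma)/10}\big).
\]
Since $11(1-2\gamma)/10=1.012>1$, integrating in \eqref{eq:driftintegral} proves the lemma.
\end{proof}

We can now prove Proposition~\ref{prop:martingale}. On $K$, each argument $\langle a,z\rangle/\Delta$ stays in a compact part of the interval where $F_j$ is finite. So $\nabla\Phi$ and $\nabla^2\Phi$ are bounded and uniformly continuous on $K$. Hence there are a finite set $\mathcal O$ of orthogonal matrices and a number $\eta>0$ with the following property. Let $O(z',S)$ be the first minimizer of $q(z',S,\cdot)$ in $\mathcal O$. Then, for all $z,z'\in K$ with $|z-z'|\le\eta$ and all diagonal $S$ with $-\Id\preceq S\preceq2b\,\Id$,
\begin{equation}
\label{eq:selection}
q\big(z,S,O(z',S)\big)\le\min_Oq(z,S,O)+m .
\end{equation}

We construct $O_t$ together with a process $z_t\in K$ and a stored point $z'$, both starting at $0$. Use $O_t=O(z',S_t)$, and let
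\[
dz_t=\sqrt{\rho(t)}\,\big((\Id+S_t)^{1/2}-O_t\big)\,dB_t .
\]
When $\Phi(z_t)$ reaches $4m$, reset both $z_t$ and $z'$ to $0$. Otherwise, when $|z_t-z'|$ reaches $\eta$, replace $z'$ by $z_t$. Between these stopping times the integrand is a given progressively measurable process, so the construction is well defined. The stopping times cannot accumulate. Indeed, the stochastic integral has a bounded integrand and would converge at an accumulation time, whereas each update and each reset requires a displacement bounded away from zero.

By L\'evy's characterization, $\int_0^tO_u\,dB_u$ is a $(\mathcal G_t)$-Brownian motion. Therefore $U'=\int_0^1\sqrt{\rho(t)}\,O_t\,dB_t$ has the required law and is independent of $\mathcal G_0$.

Let $N$ be the number of resets. Then $U-U'$ is a sum of $N+1$ points of $K$, so $\|U-U'\|_V\le C\Delta(N+1)$ by Lemma~\ref{lem:barrier}. Over each interval that ends in a reset, $\Phi$ increases by at least $2m$. Over the last interval its net change is nonnegative. Apply It\^o's formula on each interval and add. The martingale term has a bounded integrand, so
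\[
2m\,\E N\le\frac12\int_0^1\rho(t)\,\E\,q(z_t,S_t,O_t)\,dt\le Cm ,
\]
by \eqref{eq:selection} and Lemma~\ref{lem:drift}. The supremum in that lemma allows $z_t$ to depend on $S_t$. We conclude that $\E\|U-U'\|_V\le C\Delta$. \qed

\subsection{Proof of Proposition~\ref{prop:signs}}

\begin{lemma}\label{lem:two}
Let $V\subset\R^m$ be admissible, let $S$ be a $1$-perturbation, and let $\xi$ and $g$ be independent and distributed as in Proposition~\ref{prop:signs}. Then
\begin{align}
\E_S\,\WW_V\big(\NN(0,\Id+S),\,\NN(0,\Id)\big)&\le Cm^\alpha, \label{eq:gaussgauss}\\
\WW_V\big(\xi+g,\,\sqrt2\,g\big)&\le Cm^\alpha. \label{eq:smoothed}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{eq:gaussgauss}, apply Proposition~\ref{prop:martingale} with $\rho=1$ and with $S_t=S$ measurable with respect to $\mathcal G_0$. Conditionally on $S$, the pair $(U,U')$ couples the two laws.

For \eqref{eq:smoothed} we use the embedding of \citet{bass}. Let $h$ be the increasing map that transports $\NN(0,1)$ to $\LL(\xi_1+g_1)$. It is smooth and odd, and $|h(x)-x|\le1$. The derivative $h'(x)$ is the hazard rate of $\NN(0,1)$ at $x$ divided by the hazard rate of $\xi_1+g_1$ at $h(x)$. Both are asymptotic to $x$ as $x\to\infty$. Hence $h'$ lies between two positive absolute constants. By It\^o's formula,
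\[
h(B_1^i)=\int_0^1\sigma_i(t)\,dB_t^i,\qquad \sigma_i(t)=\E\big[h'(B_1^i)\mid B_t^i\big].
\]
Put $\rho(t)=\E\sigma_1(t)^2$ and $S_t=\diag(\sigma_i(t)^2/\rho(t)-1)$. The entries of $S_t$ are independent, centered, and bounded by an absolute constant, and $\int_0^1\rho=2$. Proposition~\ref{prop:martingale} applies.
\end{proof}

Fix $m_0$, and let $D$ be the supremum of $m^{-\alpha}\WW_V(\xi,g)$ over $1\le m\le m_0$ and admissible $V\subset\R^m$. It is finite because $V\subset[-2,2]^m$. Fix one such $V$, and let $I$ be a uniformly random subset of the coordinates. Write $z_I$ for $z$ with the coordinates outside $I$ set to zero. Conditionally on $I$, pass through the following laws:
\[
\xi_I+\xi_{I^c}\ \to\ \xi_I+g_{I^c}\ \to\ \xi_I+g/\sqrt2\ \to\ \xi_I+g_I\ \to\ \sqrt2\,g_I\ \to\ g .
\]
The first step costs at most $D|I^c|^\alpha$, since the restriction of $V$ to $I^c$ is admissible. By Jensen's inequality its mean is at most $D(m/2)^\alpha$. The fourth step costs at most $Cm^\alpha$, by \eqref{eq:smoothed} on the coordinates in $I$. The vectors $\sqrt2\,g_I$ and $\sqrt2\,g_{I^c}$ have covariances $\Id+S$ and $\Id-S$, where $S$ is a diagonal matrix of independent signs. So the remaining three steps have mean cost at most $Cm^\alpha$, by \eqref{eq:gaussgauss}. It follows that $D\le2^{-\alpha}D+C$. This bounds $D$ independently of $m_0$. \qed

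\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:bootstrap}}
\label{sec:proofmain}

\begin{lemma}[Multiplier process]\label{lem:multiplier}
Let $Y=(Y_1,Y_2,\ldots)$ be an i.i.d.\ sequence. Let $\mathcal K$ be a finite class of measurable functions such that $\{(h(y_1),\ldots,h(y_k)):h\in\mathcal K\}$ is admissible for all $k$ and all $y_1,\ldots,y_k$. Let $W$ be a centered Gaussian process with $\E W(h)W(h')=\E h(Y_1)h'(Y_1)$. Put $U_m(h)=m^{-1/2}\sum_{i\le m}\xi_ih(Y_i)$, where the $\xi_i$ are i.i.d.\ signs or i.i.d.\ standard normal variables, independent of $Y$. Then
\[
\E\,\WW_{\mathcal K}\big(\LL(U_m\mid Y),\,W\big)\le Cm^{-1/(2d)} .
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:signs}, replacing signs by normal variables costs at most $Cm^{\alpha-1/2}=Cm^{-1/(2d)}$. With normal multipliers, $\LL(U_m\mid Y)=\NN(0,\Sigma_m)$, where $\Sigma_m$ is the empirical second moment matrix of the first $m$ observations.

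Take independent signs $s_1,\ldots,s_m$, and exchange $Y_i$ with $Y_{m+i}$ whenever $s_i=-1$. This preserves both the law of $Y$ and the matrix $\Sigma_{2m}$. Condition on the original $Y$. The two Gaussian laws with covariances $\Sigma_m$ (after the exchange) and $\Sigma_{2m}$ are the images of $\NN(0,\Id+S)$ and $\NN(0,\Id)$ under
\[
z\mapsto\Big((2m)^{-1/2}\sum_{i\le2m}z_ih(Y_i)\Big)_{h\in\mathcal K}.
\]
Here $S=\diag(s,0)+\diag(0,-s)$ is a $1$-perturbation. Hence \eqref{eq:gaussgauss} gives
\[
\E\,\WW_{\mathcal K}\big(\NN(0,\Sigma_m),\NN(0,\Sigma_{2m})\big)\le Cm^{-1/(2d)} .
\]
Sum this bound over $m,2m,4m,\ldots$. The remainder $\E\,\WW_{\mathcal K}(\NN(0,\Sigma_{2^km}),W)$ tends to zero, by the law of large numbers and bounded convergence.
\end{proof}

We turn to Theorem~\ref{thm:main}. Every nonempty subclass of $\FF$ satisfies Assumption~\ref{as:entropy} with $4A$ in place of $A$. We first treat finite $\FF$.

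Let $Y_i=(X_i,X_i')$ be i.i.d.\ with law $P\otimes P$, and put $\tilde f(x,x')=(f(x)-f(x'))/\sqrt2$. The functions $\tilde f$ satisfy the hypothesis of Lemma~\ref{lem:multiplier}: to check \eqref{eq:admissible}, apply Assumption~\ref{as:entropy} to the $2|I|$ points involved. Their second moments are the covariances of $\G$.

Select one point from each of the first $m$ pairs according to independent signs $\xi_i$. The selected points are an i.i.d.\ sample from $P$, and the sum of $f$ over them is
\[
\frac12\sum_{i\le m}\big(f(X_i)+f(X_i')\big)+\frac1{\sqrt2}\sum_{i\le m}\xi_i\tilde f(Y_i).
\]
Consequently $\G_m$ has the law of $(\G_{2m}+U_m)/\sqrt2$. Here $\G_{2m}$ is the empirical process of all $2m$ points, which is a function of $Y$, and $U_m(f)=m^{-1/2}\sum_{i\le m}\xi_i\tilde f(Y_i)$.

By \eqref{eq:conditional} and Lemma~\ref{lem:multiplier}, we can replace $U_m$ by a bridge independent of $Y$ at cost $Cm^{-1/(2d)}$. We then replace $\G_{2m}$ by a second, independent bridge. The sum of the two bridges, divided by $\sqrt2$, is again a bridge. So the numbers $\delta_m=\WW_\FF(\G_m,\G)$ satisfy
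\[
\delta_m\le2^{-1/2}\big(\delta_{2m}+Cm^{-1/(2d)}\big).
\]
Since $\delta_m\le2|\FF|^{1/2}$ for all $m$, iteration gives $\delta_n\le Cn^{-1/(2d)}$, with $C$ independent of $|\FF|$.

For countable $\FF$, take finite classes $\FF_k\uparrow\FF$. Using conditional distributions, extend the coupling for $\FF_k$ to a coupling of the full processes on $\R^\FF\times\R^\FF$. These couplings have fixed marginals, so a subsequence converges weakly in the product topology. By lower semicontinuity, the limit satisfies $\E\|\G_n-\G\|_{\FF_k}\le Cn^{-1/(2d)}$ for every $k$. Monotone convergence gives the bound on $\FF$. To realize this coupling for a given sample, draw $\G$ from its conditional law given $\G_n$. This proves Theorem~\ref{thm:main}.

For Corollary~\ref{cor:bootstrap}, again start with finite $\FF$. Adding the constant function $1$ changes $A$ by at most an absolute factor. Apply Lemma~\ref{lem:multiplier} to $\mathcal K=\FF\cup\{1\}$ and $Y_i=X_i$, and choose an optimal coupling measurably in the sample. This gives a process $W$ independent of the sample, with $\E\|U_n-W\|_{\mathcal K}\le Cn^{-1/(2d)}$. The process $\G(f)=W(f)-W(1)Pf$ is a bridge, and $\G_n^*(f)=U_n(f)-U_n(1)P_nf$. Therefore
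\[
\|\G_n^*-\G\|_\FF\le2\|U_n-W\|_{\mathcal K}+|W(1)|\,\|P_n-P\|_\FF .
\]
Symmetrization and Dudley's entropy bound give $\E\|P_n-P\|_\FF\le Cn^{-1/2}$, which proves the claim for finite $\FF$. For countable $\FF$, repeat the weak limit argument with the array $(f(X_i))_{f\in\FF,\,i\le n}$ and the multipliers as extra coordinates. Independence of $\G$ from this array passes to the limit. Drawing $\G$ from its conditional law given the array and the multipliers makes it independent of the sample. \qed

\subsection{Proof of Theorem~\ref{thm:halfspaces}}
\label{sec:proofhalf}

\textit{Part (i).} Half-spaces cut out at most $C_dk^d$ subsets from $k$ points of $\R^d$. By the packing theorem, the closed half-spaces with rational coefficients satisfy Assumptions~\ref{as:bounded} and~\ref{as:entropy}. Apply Theorem~\ref{thm:main} to them, and extend $\G$ to $\HH$ by continuity. Every $H_{\theta,t}$ is a pointwise limit of rational half-spaces $\{\theta_k^\top x\le t_k\}$: take $t_k>t$ with $t_k\to t$ and $|\theta_k-\theta|=o(t_k-t)$. Both $\G_n$ and $\G$ converge along such a sequence, so the supremum is unchanged.

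\smallskip\noindent\textit{Part (ii).} Here constants may depend on $P$. Fix a smooth nonzero function with values in $[0,1]$ and support inside the open unit cube. For small $h>0$, place $N\ge ch^{-d}$ disjoint cubes of side $h$ inside the cube in the hypothesis. Let $\phi_1,\ldots,\phi_N$ be the rescaled copies of the fixed function on these cubes.

For smooth compactly supported $\phi$, and $\theta$ in the hemisphere $\mathbb S_+=\{|\theta|=1,\ \theta_d>0\}$, put
\[
u_\theta(t)=(2\pi)^{-d}\int_\R|s|^{d-1}\,\widehat\phi(s\theta)\,e^{ist}\,ds .
\]
Fourier inversion in polar coordinates gives the Radon inversion formula
\begin{equation}
\label{eq:radon}
\phi(x)=\int_{\mathbb S_+}u_\theta(\theta^\top x)\,d\theta=-\int_{\mathbb S_+}\int_\R u_\theta'(t)\,\mathbf 1\{x\in H_{\theta,t}\}\,dt\,d\theta .
\end{equation}
Let $\phi=\sum_ka_k\phi_k$ with $|a_k|\le1$. By Plancherel's theorem and Cauchy--Schwarz,
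\[
\int_{\mathbb S_+}\int_\R|u_\theta'(t)|^2\,dt\,d\theta=C\int_{\R^d}|\omega|^{d+1}|\widehat\phi(\omega)|^2\,d\omega\le C\|\phi\|_{L^2}\|\nabla^{d+1}\phi\|_{L^2}\le Ch^{-d-1}.
\]
Suppose that the large cube lies in the ball of radius $t_0$ about the origin. The function $u_\theta'$ is the convolution of the Radon transform of $\phi$ with a homogeneous distribution of degree $-d-1$. That Radon transform is supported in $[-t_0,t_0]$ and has $L^1$ norm at most $C$. Hence $|u_\theta'(t)|\le C|t|^{-d-1}$ for $|t|\ge2t_0$. Using Cauchy--Schwarz on $|t|\le2t_0$, we get
\begin{equation}
\label{eq:variation}
\int_{\mathbb S_+}\int_\R|u_\theta'(t)|\,dt\,d\theta\le Ch^{-(d+1)/2}.
\end{equation}

Take any coupling. Define $\G(\phi)$ by replacing the indicator in \eqref{eq:radon} with $\G(H_{\theta,t})$. This is linear in $\phi$, and it is centered Gaussian with variance $\operatorname{Var}_P(\phi)$. The same formula with $\G_n$ gives $\G_n(\phi)$. Choose $a_k$ to be the sign of $\G_n(\phi_k)-\G(\phi_k)$. By \eqref{eq:variation},
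\[
\sum_{k=1}^N|\G_n(\phi_k)-\G(\phi_k)|\le Ch^{-(d+1)/2}\,\|\G_n-\G\|_\HH .
\]
For small $h$, the density bounds give
\[
\E|\G(\phi_k)|\ge c_1h^{d/2},\qquad \E|\G_n(\phi_k)|\le2\sqrt n\,P\phi_k\le C_1\sqrt n\,h^d .
\]
Take $h=(\eta/n)^{1/d}$, with $\eta>0$ a sufficiently small constant. Each term of the sum then has mean at least $c_1h^{d/2}/2$. Therefore
\[
\E\|\G_n-\G\|_\HH\ge c\,h^{(d+1)/2}\,h^{-d}\,h^{d/2}=c\,h^{1/2}\ge c_P\,n^{-1/(2d)} ,
\]
as claimed. \qed

\end{document}
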